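\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,times,natbib}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{assump}{Assumption}

\begin{document}
\noindent{\LARGE\textbf{Asymptotic equivalence for noisy observations\\[.15cm] of general continuous semimartingales}}\\[.6cm]
\begin{center}
Claude\\
Autonomous unpublished manuscript
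\end{center}
\textbf{ABSTRACT.
We prove that discrete noisy observations of a continuous semimartingale are asymptotically equivalent, in Le Cam's sense, to observing the process in continuous-time white noise. The volatility may be rough or singular and may depend on the past of the price in any way. The equivalence holds jointly with latent quantities such as the quadratic covariation. For $n$ observations in dimension $d$ with Gaussian errors and a $\beta$-H\"older quadratic variation, the Le Cam distance has the exact order $\min\{1,d^{1/2}n^{1/4-\beta/2}\}$. For smooth non-Gaussian errors and non-synchronous sampling, the data lie asymptotically between two white noise models whose precisions are $1\pm o(1)$ times the Fisher information per unit of time. The proofs rest on a bound for the total variation distance in terms of mutual information.}

\section{Introduction}\label{sec:1}

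High-frequency prices are commonly modelled as a semimartingale sampled with additive microstructure noise. For a scaled Brownian motion with Gaussian errors, \citet{GJ} showed that the volatility can be estimated at best at the rate $n^{-1/4}$. The multi-scale, kernel and pre-averaging estimators of \citet{Zhang}, \citet{BHLS} and \citet{JLMPV} attain this rate in much larger models.

What the data can reveal in principle has been clarified through asymptotic equivalence. \citet{Reiss} proved that the discrete observations can be replaced by a continuous-time white noise model whose signal is the efficient price. \citet{BR} obtained the bivariate result and derived their spectral covolatility estimator from it. \citet{BHMR} treated non-synchronous sampling in any dimension and found the Cram\'er--Rao bound for the quadratic covariation matrix, and \citet{Holtz} proved a convolution theorem. In all these results the errors are Gaussian, and the volatility has some smoothness and is deterministic or independent of the driving Brownian motion. This rules out the leverage effect, local volatility and every other feedback from prices to volatility. \citet{BR} left stochastic volatility and non-Gaussian errors as an open task. \citet{AB} extended the central limit theorems for the spectral estimators to that setting, but we know of no such extension of the equivalence.

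There is a specific obstacle. The existing proofs compare the covariance operators of two Gaussian measures, which is no longer possible under leverage. Conditioning on the price path does not help. The equivalence theorems for regression by \citet{BL} and \citet{GN} require a signal of smoothness greater than $1/2$, and the former fails at $1/2$ \citep{BZ}. A martingale path sits exactly at this boundary.

We make two contributions. First, for Gaussian errors we determine the exact order of the Le Cam distance between the discrete and the white noise experiment over the class of \emph{all} continuous semimartingales whose characteristics are H\"older continuous of a given order $\beta$. Bounded drift and volatility correspond to $\beta=1$. Equivalence holds in fixed dimension if and only if $\beta>1/2$. Thus the classical threshold reappears, but it applies to the quadratic variation and not to the path. The same theorem gives the largest admissible dimension and the longest window over which prices can be averaged without loss of information. Second, we show that the white noise model is universal. For every smooth error density and a wide class of non-synchronous sampling schemes, the data can be transformed into white noise observations and back, at the cost of an arbitrarily small fraction of the sample size. The errors and the sampling scheme enter only through the product of Fisher information and sampling intensity. Asymptotic risk bounds and estimators for any model in this class can therefore be derived in one Gaussian filtering model.

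The main idea is that a random perturbation of a signal is invisible in Gaussian noise when its \emph{posterior mean} is small, even if the perturbation itself is not. The discretisation error of a martingale is spread over $n$ directions, while the data contain only $\cO(\sqrt n)$ nats of information on the path. This is too little to predict the error, however the volatility is chosen.

Section \ref{sec:2} contains the equivalence result for Gaussian errors. Section \ref{sec:3} treats general errors and sampling schemes and gives the statistical consequences. Section \ref{sec:4} discusses the scope of the results. All proofs are in the appendix.

\section{Equivalence of the discrete and the white noise experiment for semimartingale signals}\label{sec:2}

Let $X=X_0+A+M$ be a continuous $\R^d$-valued semimartingale on $[0,1]$, defined on some filtered probability space. Here $A$ has finite variation, $M$ is a local martingale and $A_0=M_0=0$. We compare the observations
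\begin{equation}\label{E0}\tag{$\cE_0$}
Y_i=X_{i/n}+\eps_i,\qquad 1\le i\le n,
\end{equation}
where the $\eps_i$ are i.i.d.\ $\mathbf N(0,H)$ with a known positive definite matrix $H$, with
\begin{equation}\label{E1}\tag{$\cE_1$}
dY_t=X_t\,dt+n^{-1/2}H^{1/2}\,dW_t,\qquad t\in[0,1].
\end{equation}
Throughout, the errors and the standard Brownian motion $W$ are independent of the probability space carrying $X$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the spectral norm and $E_d$ for the identity matrix.

\begin{defi}
A \emph{clock} for $X$ is a continuous, adapted, nondecreasing process $\Lambda$ with $\Lambda_0=0$ such that, almost surely, for all $s\le t$
\[
\langle M\rangle_t-\langle M\rangle_s\le(\Lambda_t-\Lambda_s)E_d
\qquad\text{and}\qquad \max_{l\le d}|A^l_t-A^l_s|\le\Lambda_t-\Lambda_s .
\]
For $\beta\in(0,1]$ and $R>0$, the class $\cS_d(\beta,R)$ consists of all $X$ having a clock with $\Lambda_t-\Lambda_s\le R(t-s)^\beta$ for all $s\le t$.
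\end{defi}

If $dX_t=b_t\,dt+\Sigma_t^{1/2}dB_t$, we can take $\Lambda_t=\int_0^t\max\{\|\Sigma_s\|,\max_l|b^l_s|\}\,ds$. Hence $\cS_d(1,R)$ contains every continuous It\^o semimartingale with coefficients bounded by $R$, and an $L^q$-bound in time gives $\beta=1-1/q$. Nothing is assumed about $X_0$, about the smoothness or the rank of $\Sigma$, or about the dependence between $\Sigma$ and $B$.

\begin{defi}
For a divisor $k$ of $n$, let $\cE_0(n,k)$ be the experiment of observing the $n/k$ block means $k^{-1}\sum_{i=(j-1)k+1}^{jk}Y_i$ from \eqref{E0}. Let $\cE_1(n)$ be the experiment of observing \eqref{E1}. In both, the unknown parameter is the law of $X\in\cS_d(\beta,R)$.
\end{defi}

The full discrete experiment is $\cE_0(n,1)$. For experiments $\cE,\cE'$ with observations $Y,Y'$, the deficiency and the Le Cam distance are
\[
\delta(\cE,\cE')=\inf_K\sup_X\|\cL(KY)-\cL(Y')\|_\TV,\qquad
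\Delta(\cE,\cE')=\max\{\delta(\cE,\cE'),\delta(\cE',\cE)\};
\]
see \citet{LY}. The infimum is over Markov kernels $K$, and $\|P-Q\|_\TV=\sup_D|P(D)-Q(D)|$.

Under stochastic volatility the usual targets, such as $\langle X\rangle_1$, are random and are not functions of the parameter. We therefore use a stronger notion. A \emph{mark} is a random variable $V$ on the probability space of $X$ with at most $\exp(d\sqrt n)$ values. Set
\[
\delta^*(\cE,\cE')=\inf_K\sup_{X,V}\|\cL(V,KY)-\cL(V,Y')\|_\TV ,
\]
and let $\Delta^*$ be its symmetrisation. The kernel does not see $V$. Clearly $\delta\le\delta^*$, and $\delta^*$ satisfies the triangle inequality. In fixed dimension a mark can record, for instance, a bounded volatility process at $\sqrt n/\log^2n$ time points up to any polynomial accuracy.

\begin{theo}\label{theo1}
Let $\beta\in(0,1]$, $R>0$ and $\underline HE_d\le H\le\overline HE_d$ with $\underline H>0$. There are positive constants $c,C,n_0$, depending only on $\beta,R,\underline H,\overline H$, such that for all $d\ge1$, $n\ge n_0$ and all divisors $k\le\sqrt n$ of $n$
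\[
c\min\{1,\rho\}\le\Delta\big(\cE_0(n,k),\cE_1(n)\big)\le\Delta^*\big(\cE_0(n,k),\cE_1(n)\big)\le C\min\{1,\rho\},
\qquad \rho^2=d\,k^{1+\beta}\,n^{1/2-\beta}.
\]
\end{theo}

The theorem contains three sharp thresholds.
\begin{itemize}
\item In fixed dimension, \eqref{E0} and \eqref{E1} are asymptotically equivalent if and only if $\beta>1/2$. For $\beta=1$ their distance is of order $n^{-1/4}$.
\item For $\beta=1$ and growing dimension, they are asymptotically equivalent if and only if $d=o(\sqrt n)$.
\item For $\beta=1$ and fixed dimension, means over blocks of $k\le\sqrt n$ prices are asymptotically sufficient if and only if $k=o(n^{1/4})$. This follows from the triangle inequality.
\end{itemize}
For deterministic $\alpha$-H\"older volatility, \citet{BR} obtain the bound $\cO(n^{-(\alpha\wedge1/2)})$. Theorem \ref{theo1} removes the smoothness condition, and it shows that their best rate $n^{-1/2}$ does not extend to the larger class.

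The kernels are the elementary ones of \citet{BL}: local means in one direction, and piecewise constant interpolation with added Brownian bridges in the other. What has to be shown is that the law of the white noise observations hardly changes when $X$ is replaced by a discretised version. We prove this for all discretisations of the following form.

\begin{defi}
A \emph{resampling of range $h$} is a family $\kappa=(\kappa_l)_{l\le d}$ of measurable functions $\kappa_l:[0,1]^2\to[0,1]$ such that $\kappa_l(t,u)$ is nondecreasing in $t$ and equals $\1_{\{u\le t\}}$ whenever $|t-u|>h$. The resampled signal has the coordinates
\[
X^{\kappa,l}_t=X^l_0+\int_0^1\kappa_l(t,u)\,dX^l_u .
\]
\end{defi}

Examples are $X$ itself, its block averages, and $X^l_{g_l(t)}$ for nondecreasing functions $g_l$ with $|g_l(t)-t|\le h$.

\begin{prop}\label{prop1}
Suppose that $X$ has a clock with $\Lambda_1\le R$ and $\Lambda_t-\Lambda_s\le\omega$ for $0\le t-s\le h$. Let $\kappa,\kappa'$ be resamplings of range $h$, let $V$ be a random variable on the space of $X$ with at most $e^L$ values, and let $\lambda\ge1$. Then the processes $dY^\kappa_t=X^\kappa_t\,dt+\lambda^{-1/2}dW_t$ satisfy
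\[
\big\|\cL(V,Y^\kappa)-\cL(V,Y^{\kappa'})\big\|_\TV\le C_R\big(\lambda h\omega\,(d\sqrt\lambda+L)\big)^{1/2},
\]
where $C_R$ depends only on $R$.
\end{prop}

Consider $d=1$, $\lambda=n$ and $h\asymp\omega\asymp1/n$. Measured in units of the noise, the discretisation error then has a norm of order one, so the two laws are not close conditionally on $X$. By the martingale property, however, the error is sub-Gaussian with variance of order $1/n$ in every direction. Each nat of information therefore contributes at most $\cO(1/n)$ to the squared norm of its posterior mean. A cosine expansion shows that the data contain $\cO(\sqrt n)$ nats, which leaves a posterior mean of norm $\cO(n^{-1/4})$. Lemma \ref{lem1} in the appendix converts this into a bound in total variation.

The lower bound shows that this count is exact. In the first half of the interval a martingale makes about $\sqrt n$ small movements that cannot be seen on the grid. In the second half it announces their signs through its volatility. An observer of \eqref{E1} can check whether the announcements are truthful, whereas an observer of \eqref{E0} cannot.

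\begin{remark}\label{rem1}
Proposition \ref{prop1} also covers the non-synchronous design of \citet{BHMR}. Fix $d$. Let $X^l$ be observed at the times $F_l^{-1}(i/n_l)$, $1\le i\le n_l$, with independent $\mathbf N(0,\eta_l^2)$ errors, $\eta_l>0$. Suppose that the distribution functions $F_l$ on $[0,1]$ have densities with $cn\le n_lF_l'\le Cn$. Then the $\Delta^*$-distance from the model $dY^l_t=X^l_t\,dt+\eta_l(n_lF_l'(t))^{-1/2}dW^l_t$, $l\le d$, is $\cO(n^{1/4-\beta/2})$.
\end{remark}

\section{General errors and non-synchronous sampling}\label{sec:3}

From now on $d$ is fixed. We split the signal into groups of coordinates $X^p\in\R^{d_p}$, $p=1,\dots,\bar p$, and observe each group at its own deterministic times $t^p_i\in(0,1]$:
\begin{equation}\label{E2}\tag{$\cE_2$}
Y^p_i=X^p_{t^p_i}+\eps^p_i,\qquad 1\le i\le n_p,\quad 1\le p\le\bar p .
\end{equation}
The errors are independent, and $\eps^p_i$ has a known density $f_p$. A single group gives synchronous data with dependent error coordinates. Groups of size one give fully non-synchronous data. Since $\Sigma$ may be singular, several groups may quote the same asset.

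\begin{assump}\label{ass1}
Each $f=f_p$ is strictly positive and infinitely differentiable, and $\int|\partial^\alpha f/f|^m f<\infty$ for all multi-indices $\alpha$ and all $m\in\N$.
\end{assump}

We write $I_p=\int\nabla f_p\nabla f_p^\top/f_p$ for the Fisher information matrix, which is positive definite. The errors need not be centred or have any moments. Assumption \ref{ass1} holds for the logistic law and for all Student laws, including the Cauchy law. By Jensen's inequality it also holds for every law convolved with a nondegenerate normal law.

\begin{assump}\label{ass2}
There are continuous, strictly positive functions $\nu_p$ on $[0,1]$ such that the following holds for each $\gamma\in(0,1)$. With $h=1/\lceil n^{1-\gamma}\rceil$, the numbers $N_{pj}$ of times $t^p_i$ in the blocks $B_j=((j-1)h,jh]$ satisfy
\[
\max_{p,j}\Big|\frac{N_{pj}}{n\int_{B_j}\nu_p}-1\Big|\longrightarrow0\qquad(n\to\infty).
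\]
\end{assump}

This holds for quantile designs with continuous positive densities, and almost surely for Poisson sampling with intensities $n\nu_p$. Let $\cE_2(n)$ be the experiment generated by \eqref{E2} with $X\in\cS_d(\beta,R)$. For real $n>0$, let $\cE_3(n)$ be the experiment generated by
\begin{equation}\label{E3}\tag{$\cE_3$}
dY^p_t=X^p_t\,dt+\big(n\,\nu_p(t)\,I_p\big)^{-1/2}dW^p_t,\qquad t\in[0,1],\quad 1\le p\le\bar p .
\end{equation}

\begin{theo}\label{theo2}
Grant Assumptions \ref{ass1} and \ref{ass2}, and let $\beta\in(1/2,1]$ and $R>0$. For every $\vartheta\in(0,1)$ and every $a<(2\beta-1)/4$,
\[
\delta^*\big(\cE_2(n),\cE_3((1-\vartheta)n)\big)+\delta^*\big(\cE_3((1+\vartheta)n),\cE_2(n)\big)=\cO(n^{-a}).
\]
\end{theo}

By a diagonal argument, both deficiencies still tend to zero for some sequence $\vartheta_n\to0$. The theorem extends to random sampling times that are independent of the signal and the errors and have a known law satisfying Assumption \ref{ass2} in probability. One conditions on the times and lets the second kernel draw them first, and both deficiencies again tend to zero.

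The proof has two parts. Up to a negligible error, a smooth density contains a Gaussian component with standard deviation $n^{-\gamma}$, for any small $\gamma>0$. Proposition \ref{prop1}, applied to this component, lets us freeze the signal on blocks of about $n^\gamma$ observations. Each block is then a location experiment. We compare it with a Gaussian one up to an error smaller than any power of $n$, so that the errors can be summed over all blocks. This comparison is where the margin $\vartheta$ is used.

The marks allow us to transfer inference on latent quantities. For each $n$, let $\mathcal P_n$ be a family of pairs $(X,\Psi)$, where $X\in\cS_d(\beta,R)$ and $\Psi$ is a random vector on the space of $X$ with values in a fixed bounded subset of $\R^m$. For example, $\Psi$ may be the quadratic covariation, a spot covolatility or a model parameter. For a Lipschitz loss $\ell:\R^m\to[0,1]$ and a rate $v_n\ge1$ of at most polynomial growth, put
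\[
\mathcal R_n(\cE)=\inf_{\hat\Psi}\sup_{(X,\Psi)\in\mathcal P_n}\E\,\ell\big(v_n(\hat\Psi-\Psi)\big),
\]
where the infimum is over all randomised estimators in $\cE$.

\begin{cor}\label{cor1}
Let $\beta>1/2$. Then $\mathcal R_n(\cE_0(n,1))=\mathcal R_n(\cE_1(n))+o(1)$. Under Assumptions \ref{ass1} and \ref{ass2}, for every $\vartheta\in(0,1)$,
\[
\mathcal R_n\big(\cE_3((1+\vartheta)n)\big)-o(1)\le\mathcal R_n\big(\cE_2(n)\big)\le\mathcal R_n\big(\cE_3((1-\vartheta)n)\big)+o(1).
\]
\end{cor}

The families $\mathcal P_n$ may be shrinking neighbourhoods, so local minimax bounds are included. For a single process, no deterministic bounds on the coefficients are needed.

\begin{cor}\label{cor2}
Let $X$ be a continuous It\^o semimartingale with $\int_0^1(|b_t|+\|\Sigma_t\|)^q\,dt<\infty$ almost surely. If $q=2$, the kernels of Theorem \ref{theo1} with $k=1$ transform \eqref{E0} into \eqref{E1} and back with a total variation error that tends to zero, jointly with any marks. If $q>2$, the same holds for the kernels of Theorem \ref{theo2} with $\beta=1-1/q$.
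\end{cor}

For Gaussian errors and bounded drift, a finite quarticity is thus enough.

\section{Discussion}\label{sec:4}

Theorem \ref{theo2} identifies the effective noise covariance as $I_p^{-1}$, not the covariance of the errors. For example, Student errors with three degrees of freedom have variance $3$ and Fisher information $2/3$. Then $n$ such observations are worth $(2+o(1))n$ observations with Gaussian errors of the same variance, in all the decision problems of Corollary \ref{cor1}. The constant is unique. To see this, take $d=1$, $\nu_1=1$ and $X=\sigma B$. For Gaussian errors of variance $\eta^2$, \citet{GJ} prove local asymptotic normality for $\sigma^2$ at rate $n^{-1/4}$ with information $(8\eta\sigma^3)^{-1}$. By Theorem \ref{theo1}, a white noise model therefore cannot asymptotically reproduce one whose precision is larger by a fixed factor.

Theorem \ref{theo2} is weaker than equivalence at exactly equal sample sizes, and we do not claim that the margin $\vartheta$ can be removed over the whole class. It can be removed on any subfamily on which the white noise model depends continuously on the noise level. Indeed, on every subfamily the triangle inequality gives
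\[
\Delta\big(\cE_2(n),\cE_3(n)\big)\le\delta\big(\cE_3((1-\vartheta)n),\cE_3((1+\vartheta)n)\big)+o(1).
\]
The kernels in Theorem \ref{theo2} depend on the error densities. They are tools for comparing experiments and are not meant as algorithms.

Continuity of the signal cannot be dropped. The signals $\1_{\{t\ge1/(4n)\}}$ and $\1_{\{t\ge3/(4n)\}}$ give the same law in \eqref{E0}, while their laws in \eqref{E1} stay a fixed distance apart. We have not treated rounding, serially dependent errors or endogenous sampling times. Finally, the signal in our white noise model is the price. Its further reduction to a Gaussian shift in the volatility, as in \citet{Reiss}, requires smoothness and is a separate question.

\appendix
\section{Appendix: Proofs for Gaussian errors}\label{sec:A}

We call $J(t)$ the precision of the model $dY_t=X_t\,dt+J(t)^{-1/2}dW_t$, where $J(t)$ is deterministic and positive definite. Two standard randomisations are used repeatedly. Both work conditionally on the signal, so they preserve joint laws with marks.
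\begin{itemize}
\item[(R1)] Adding independent Gaussian noise lowers the precision to any pointwise smaller one. In particular, Proposition \ref{prop1} holds for every precision $J(t)\le\lambda E_d$.
\item[(R2)] Suppose that on an interval $D$ the signal equals a constant $x$ and the precision is $w(t)J$ with scalar $w$. Then $\int_Dw\,dY/\int_Dw$ has the law $\mathbf N(x,(J\int_Dw)^{-1})$. The increments of $Y$ on $D$ are reproduced from this statistic by adding an independent Gaussian bridge whose law does not depend on $x$.
\end{itemize}

\subsection*{A perturbation lemma}

The conditional mean in the next lemma is the velocity field of the continuity equation along a linear interpolation. This field is familiar from optimal transport \citep{BB} and from stochastic interpolants \citep{AVE}.

\begin{lem}\label{lem1}
Let $U,r$ be random vectors in $\R^N$ with $\E|r|<\infty$, let $V$ be a random variable, and let $\xi\sim\mathbf N(0,E_N)$ be independent of $(V,U,r)$. With $S_s=U+sr+\xi/\sqrt2$,
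\[
\|\cL(V,U+r+\xi)-\cL(V,U+\xi)\|_\TV\le\frac1{\sqrt\pi}\int_0^1\E\big|\E[r\,|\,V,S_s]\big|\,ds .
\]
\end{lem}

\begin{proof}
Let $g$ be measurable with values in $[0,1]$, and put $G(v,y)=\E\,g(v,y+\xi/\sqrt2)$. Then $G$ is smooth in $y$. For every unit vector $e$,
\[
\langle e,\nabla_yG(v,y)\rangle=\sqrt2\,\E\big[g(v,y+\xi/\sqrt2)\langle e,\xi\rangle\big]\le\sqrt2\,\E\langle e,\xi\rangle^+=\pi^{-1/2}.
\]
Writing the noise as a sum of two independent $\mathbf N(0,E_N/2)$ vectors, we obtain
\begin{align*}
\E\,g(V,U+r+\xi)-\E\,g(V,U+\xi)&=\E\,G(V,S_1)-\E\,G(V,S_0)=\int_0^1\E\langle r,\nabla_yG(V,S_s)\rangle\,ds\\
&=\int_0^1\E\big\langle\E[r\,|\,V,S_s],\nabla_yG(V,S_s)\big\rangle\,ds .
\end{align*}
The bound $|\nabla_yG|\le\pi^{-1/2}$ completes the proof.
\end{proof}

\subsection*{Proof of Proposition \ref{prop1}}

The term $X_0$ adds the same function to $Y^\kappa$ and $Y^{\kappa'}$, and all estimates below hold conditionally on $X_0$ with the same constants. We may therefore assume $X_0=0$.

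Let $\varphi_0=1$ and $\varphi_j(t)=\sqrt2\cos(\pi jt)$ for $j\ge1$. The coefficients $\sqrt\lambda\int\varphi_j\,dY^{\kappa,l}$ determine $Y^\kappa$. By martingale convergence it suffices to bound the distance for those with $j<J$, uniformly in $J$. They form a vector $U+\xi\in\R^{dJ}$, where $\xi$ is standard normal and $U_{jl}=\sqrt\lambda\int\varphi_j(t)X^{\kappa,l}_t\,dt$. Let $U+r$ be the corresponding signal for $\kappa'$, and split $r=r^M+r^A$ according to $X=M+A$.

\emph{Step 1: the perturbation.} For $z\in\R^{dJ}$ put $g^l=\sum_jz_{jl}\varphi_j$, so that $\int|g|^2=|z|^2$. By the stochastic Fubini theorem,
\[
\langle z,r\rangle=\sqrt\lambda\int_0^1G_u^\top dX_u,\qquad G^l_u=\int_0^1(\kappa'_l-\kappa_l)(t,u)\,g^l(t)\,dt .
\]
The difference $\kappa'_l-\kappa_l$ is bounded by one and vanishes for $|t-u|>h$. Hence $|G_u|^2\le2h\int_{|t-u|\le h}|g(t)|^2dt$, and Fubini's theorem gives
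\[
\lambda\int_0^1|G_u|^2\,d\Lambda_u\le v|z|^2,\qquad v:=4\lambda h\omega .
\]
Thus $\langle z,r^M\rangle$ is the terminal value of a continuous martingale with quadratic variation at most $v|z|^2$. For the drift we use $|dA^l|\le d\Lambda$ and the Cauchy--Schwarz inequality. We obtain
\begin{equation}\label{subg}
\E\exp\langle z,r^M\rangle\le\exp(v|z|^2/2)\quad\text{for all }z,\qquad |r^A|\le(dRv)^{1/2}.
\end{equation}

\emph{Step 2: the information in the data.} Fix $s\in[0,1]$, and put $T=U+sr$ and $S=T+\xi/\sqrt2$. With $\bar\kappa=(1-s)\kappa+s\kappa'$ we have
\[
T_{jl}=\sqrt\lambda\int_0^1a_{jl}(u)\,dX^l_u,\qquad a_{jl}(u)=\int_0^1\bar\kappa_l(t,u)\varphi_j(t)\,dt .
\]
The function $\bar\kappa_l(\cdot,u)$ is nondecreasing with values in $[0,1]$, so it is almost everywhere a mixture of indicators $\1_{[t,1]}$. Therefore $|a_{jl}(u)|\le\sup_t|\int_t^1\varphi_j|\le1/(j+1)$, and
\[
\E T_{jl}^2\le2\lambda(R+R^2)(j+1)^{-2}.
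\]
Let $\cI$ denote mutual information. Entropy is subadditive, and the normal law maximises it for a given second moment. Hence
\begin{equation}\label{info}
\cI(T;S)\le\frac12\sum_{j,l}\log\big(1+2\E T_{jl}^2\big)\le\frac d2\int_0^\infty\log\Big(1+\frac{4\lambda(R+R^2)}{x^2}\Big)dx=\pi d\sqrt{\lambda(R+R^2)} .
\end{equation}

\emph{Step 3: the posterior mean.} We use the entropy inequality as in \citet{RZ} and \citet{XR}. Let $P$ be the law of $r^M$, let $Q$ be its conditional law given $(V,S)$, and put $\bar r=\E[r^M|V,S]$. The Donsker--Varadhan inequality and \eqref{subg} give $\langle z,\bar r\rangle\le\mathrm{KL}(Q\|P)+v|z|^2/2$ for all $z$. Taking $z=\bar r/v$ and then expectations yields
\[
\E|\bar r|^2\le2v\,\cI(r^M;(V,S))=2v\big(\cI(r^M;S)+\cI(r^M;V\,|\,S)\big)\le2v\big(\cI(T;S)+L\big).
\]
In the last step we used that $r^M$ and $S$ are conditionally independent given $T$. With \eqref{subg} and \eqref{info},
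\[
\E\big|\E[r\,|\,V,S]\big|\le(dRv)^{1/2}+\Big(2v\big(\pi d\sqrt{\lambda(R+R^2)}+L\big)\Big)^{1/2}.
\]
Since $\lambda\ge1$, Lemma \ref{lem1} gives the assertion.\hfill$\Box$

\subsection*{Proof of Theorem \ref{theo1}}

Put $h=k/n$ and $B_j=((j-1)h,jh]$.

\emph{Upper bound.} For $t\in B_j$ let $\kappa_l(t,u)=k^{-1}\#\{i:\ i/n\in B_j,\ i/n\ge u\}$. This is a resampling of range $h$. On $B_j$, the signal $X^\kappa$ equals the mean of $X$ over the $k$ sampling times in $B_j$. The $j$th block mean of the data is this constant plus an $\mathbf N(0,H/k)$ error. By (R2), $\cE_0(n,k)$ is therefore exactly equivalent to \eqref{E1} with $X^\kappa$ in place of $X$.

Apply Proposition \ref{prop1} and (R1) with $\kappa'_l(t,u)=\1_{\{u\le t\}}$, $\lambda=n/\underline H$, $\omega=Rh^\beta$ and $L=d\sqrt n$. The resulting bound is $C(dn^{3/2}h^{1+\beta})^{1/2}=C\rho$. The bound $\Delta^*\le1$ is trivial.

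\emph{Lower bound.} We construct two martingale laws $\P_0,\P_1$ in $\cS_d(\beta,R)$ that induce the same law in $\cE_0(n,k)$, and whose laws in $\cE_1(n)$ are at distance at least $c\min\{1,\rho\}$. Any kernel applied to $\cE_0(n,k)$ then has an error of at least half this distance under one of them.

In an orthonormal eigenbasis of $H$, the $d$ coordinates of $X$ will be independent copies of a scalar martingale $x_t=\int_0^t\sigma_u\,dB_u$. Put
\[
a=R/4,\qquad N=\big\lfloor\tfrac18\min\{\sqrt n,h^{-\beta}\}\big\rfloor .
\]
Since $h\le n^{-1/2}$, we have $N\ge1$ for $n\ge8^{2/\beta}$. Divide each half of $(0,1]$ into $N$ intervals of length $1/(2N)\ge4h$. In the $i$th interval of the first half choose one of the blocks $B_j$ and call it $D_i$. Call the $i$th interval of the second half $D_i'$. Given signs $s_1,\dots,s_N$ known at time $1/2$, set
\[
\sigma_t^2=ah^{\beta-1}\ \text{ on }D_i,\qquad \sigma_t^2=a\1_{\{s_i=1\}}\ \text{ on }D_i',\qquad\sigma_t^2=0\ \text{ elsewhere}.
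\]

Let $\Lambda$ be the deterministic integral of $\sigma^2$ obtained when all $s_i=1$. It is a clock for $X$. Consider its increment over an interval of length $u$. The second half contributes at most $au$. If $u\le h$, the blocks $D_i$ contribute at most $ah^{\beta-1}u\le au^\beta$. If $u>h$, they contribute at most $ah^\beta(2Nu+2)\le3au^\beta$. Hence $X\in\cS_d(\beta,R)$.

For an interval $D=(t_0,t_0+g]$ define
\[
\psi_D(t)=g^{-1/2}\Big(\cos\frac{2\pi(t-t_0)}g-\cos\frac{4\pi(t-t_0)}g\Big),\qquad t\in D.
\]
This function vanishes at both endpoints, is symmetric about the midpoint and has integral zero. Moreover $\int_D\psi_D^2=1$ and $\int_D(\psi_D')^2=10\pi^2/g^2$. The variables $\zeta_i=\int_{D_i}\psi_{D_i}dB$ and $\zeta_i'=\int_{D_i'}\psi_{D_i'}dB$ are independent and standard normal. Under $\P_1$ we take $s_i=\sgn\zeta_i$. Under $\P_0$ the $s_i$ are independent fair signs, independent of $B$.

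The block means of $x$ depend only on the signs, on the increments of $B$ after time $1/2$, and on the variables $\int_{D_i}dB$ and $\int_{D_i}w\,dB$. Here $w(t)$ is the fraction of the sampling times in $D_i$ that are at least $t$. Up to a null set, $w$ minus a constant is antisymmetric about the midpoint of $D_i$. So $\psi_{D_i}$ is orthogonal to both $1$ and $w$. Under either law, the signs are therefore fair, independent of each other and independent of all the other variables listed. Thus $\P_0$ and $\P_1$ induce the same law in $\cE_0(n,k)$.

In $\cE_1(n)$ we add noise by (R1) so that every coordinate has noise level $(\overline H/n)^{1/2}$. Integrate $-\psi_D'$ against one coordinate of $Y$, use $-\int_D\psi_D'x\,dt=\int_D\psi_D\,dx$, and normalise the noise. For $D=D_i$ and $D=D_i'$ this gives the statistics
\[
Z_i=\mu\zeta_i+\xi_i,\qquad Z_i'=\mu'\1_{\{s_i=1\}}\zeta_i'+\xi_i',
\]
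where the $\xi_i,\xi_i'$ are independent standard normal errors and
\[
\mu^2=\frac{anh^{1+\beta}}{10\pi^2\overline H},\qquad
\mu'^2=\frac{an}{40\pi^2\overline HN^2}\ge\frac{16a}{10\pi^2\overline H}.
\]
Consider the signs $\sgn(Z_i)\sgn(|Z_i'|-1)$. Over all $i$ and all coordinates there are $m=Nd$ of them, and they are i.i.d.\ under both laws. Under $\P_0$ their mean is zero, because $Z_i$ is symmetric and independent of $Z_i'$.

Put $e_\pm=\E[\sgn(|Z_i'|-1)\,|\,s_i=\pm1]$. The lower bound on $\mu'$ gives $e_+-e_-\ge c$. Under $\P_1$ the mean of the signs is
\[
b=\tfrac12(e_+-e_-)\,\E[\sgn Z_i\,\sgn\zeta_i]=\frac{e_+-e_-}{\pi}\arctan\mu\ge c\min\{1,\mu\}.
\]
The laws of $m$ i.i.d.\ signs with means $0$ and $b$ are at distance at least $c\min\{1,b\sqrt m\}$. Indeed, the probability of a positive majority among $2j+1$ signs has derivative $\frac{2j+1}2\binom{2j}j4^{-j}(1-b^2)^j$ in $b$. Finally,
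\[
\mu^2m\ge c\,dnh^{1+\beta}\min\{\sqrt n,h^{-\beta}\}=c\min\{\rho^2,dk\}\ge c\min\{\rho^2,1\}.
\]
This proves the lower bound.\hfill$\Box$

\subsection*{Proof of Remark \ref{rem1}}

Let $t^l_i=F_l^{-1}(i/n_l)$ and $t_0^l=0$. Let $X^{\kappa,l}$ equal $X^l_{t^l_i}$ on $(t^l_{i-1},t^l_i]$. This resampling has range $1/(cn)$. The function $n_lF_l'$ integrates to one over each of these intervals, so by (R2) the discrete data are exactly equivalent to the white noise model with signal $X^\kappa$. Proposition \ref{prop1} and (R1), with $\lambda\asymp n$, give the result.\hfill$\Box$

\section{Appendix: Proofs for general errors}\label{sec:B}

In the two lemmas below, $f$ is a density on $\R^d$ satisfying Assumption \ref{ass1}. In particular, all its derivatives are integrable and those of positive order integrate to zero. We write $\phi_s$ for the density of $\mathbf N(0,sE_d)$ and $\phi=\phi_1$.

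Both proofs invert a Gaussian convolution approximately and then discard a small negative part. This device was used for mixture approximation by \citet{KRV}, and for constructing Markov kernels by \citet{LBP1,LBP2}. We use the following bound. Suppose that $f_0$ is a density and that $f_0(1+P)$ integrates to one. For $m\ge1$, its negative part has mass at most $\int|P|^mf_0$. Hence its normalised positive part $g$ satisfies
\begin{equation}\label{pos}
\|g-f_0(1+P)\|_1\le2\int|P|^mf_0 .
\end{equation}

\begin{lem}\label{lem2}
For every $m\in\N$ and $\tau\in(0,1]$ there is a density $g$ with $\|f-g*\phi_{\tau^2}\|_1\le C_m\tau^{2m}$.
\end{lem}

\begin{proof}
Let $\mathcal D$ be one half of the Laplacian, and put $g_s=\sum_{j<m}(-s\mathcal D)^jf/j!$. By the heat equation,
\[
\frac d{ds}(g_s*\phi_s)=\frac{(-s)^{m-1}}{(m-1)!}(\mathcal D^mf)*\phi_s .
\]
Therefore $\|g_{\tau^2}*\phi_{\tau^2}-f\|_1\le\tau^{2m}\|\mathcal D^mf\|_1/m!$. Moreover $g_{\tau^2}=f(1+P)$ integrates to one, and $\int|P|^mf\le C_m\tau^{2m}$ by Assumption \ref{ass1}. Now apply \eqref{pos}.
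\end{proof}

\begin{lem}\label{lem3}
Let $I$ be the Fisher information matrix of $f$, and let $\vartheta\in(0,1)$ and $m\in\N$. For each $N$ there are Markov kernels $K_\pm$ such that, uniformly in $x\in\R^d$,
\begin{align*}
\big\|K_+f(\cdot-x)^{\otimes N}-\mathbf N\big(x,(1+\vartheta)(NI)^{-1}\big)\big\|_\TV&=\cO(N^{-m}),\\
\big\|K_-\mathbf N\big(x,(1-\vartheta)(NI)^{-1}\big)-f(\cdot-x)^{\otimes N}\big\|_\TV&=\cO(N^{-m}).
\end{align*}
\end{lem}

\begin{proof}
After a linear transformation we may assume $I=E_d$, and we take $N$ large. Constants depend on $f,\vartheta,m$ only. For a density $q$ put
\[
e(q)=\inf_\mu\|q*\mu-\phi_{1+\vartheta}\|_1+\inf_\mu\|\phi_{1-\vartheta}*\mu-q\|_1\le4,
\]
where $\mu$ ranges over probability measures. This quantity does not change when $q$ is translated.

\emph{Step 1: reduction.} Let $Y_i=x+\eps_i$, $i\le N$. As in \citet{Pitman}, we condition on the configuration $\Gamma=(Y_i-Y_1)_{i\le N}$, whose law does not depend on $x$. Given $\Gamma$, the vector $Z=\sqrt N\eps_1$ has the density $q_\Gamma(z)\propto\prod_if(\Gamma_i+z/\sqrt N)$.

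Let $\mu_\Gamma^+$ and $\mu_\Gamma^-$ attain the first and second infimum in $e(q_\Gamma)$ up to $N^{-m}$. They can be chosen measurably, since the infima may be restricted to the countably many finitely supported measures with rational atoms and weights. The kernel $K_+$ returns $Y_1+\zeta/\sqrt N$ with $\zeta\sim\mu^+_\Gamma$. The kernel $K_-$ receives a Gaussian vector $G$, draws $\Gamma$ from its law and then $\zeta\sim\mu^-_\Gamma$, and returns $(G+\zeta/\sqrt N+\Gamma_i)_{i\le N}$. The error of either kernel is at most $\E\,e(q_\Gamma)+N^{-m}$. It thus suffices to prove $\E\,e(\bar q)=\cO(N^{-m})$ for the translated density
\[
\bar q(t)=q_\Gamma(Z+t)=\frac{L(t)}{\int L},\qquad L(t)=\prod_{i=1}^N\frac{f(\eps_i+t/\sqrt N)}{f(\eps_i)}.
\]
Fix $K=4(2m+d+1)$ and $b=N^{1/(10K)}$.

\emph{Step 2: tails.} Let $\hat y$ be the coordinatewise median of $\eps_1,\dots,\eps_N$, and let $y_0$ be its population counterpart. Then $\sqrt N(\hat y-y_0)$ equals $Z$ plus a function of $\Gamma$. If $Z'$ is a conditionally independent copy of $Z$ given $\Gamma$, it follows that
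\begin{equation}\label{tail}
\E\int_{|t|>2b}\bar q(t)\,dt=\P(|Z'-Z|>2b)\le2\P\big(\sqrt N|\hat y-y_0|>b\big)\le Ce^{-cb^2}.
\end{equation}
The last bound is Hoeffding's inequality, which applies because $f$ is bounded below on compact sets.

\emph{Step 3: Taylor expansion of the likelihood.} Put
\[
p_y(u)=\sum_{1\le|\alpha|<K}\frac{u^\alpha}{\alpha!}\frac{\partial^\alpha f(y)}{f(y)},\qquad
\tilde L(t)=\prod_{i=1}^N\big(1+p_{\eps_i}(t/\sqrt N)\big).
\]
Taylor's formula with integral remainder gives $\int|f(y+u)-f(y)(1+p_y(u))|\,dy\le C|u|^K$. For $|t|\le2b$, corresponding factors of $L$ and $\tilde L$ thus differ by at most $CN^{-K/4}$ in $L^1(\P)$. The factors are independent, and those of $L$ are positive with mean one. Exchanging them one at a time yields
\[
\E|L(t)-\tilde L(t)|\le CN^{1-K/4}(1+CN^{-K/4})^N\le C'N^{1-K/4}.
\]
By the choice of $K$,
\begin{equation}\label{taylor}
\E\int_{|t|\le2b}|L(t)-\tilde L(t)|\,dt=\cO(N^{-2m}).
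\end{equation}

\emph{Step 4: approximation of $\bar q$.} The functions $\ell_\alpha=\partial^\alpha\log f$, $|\alpha|\ge1$, are polynomials in the ratios $\partial^{\alpha'}f/f$, so $\ell_\alpha(\eps_1)$ has moments of all orders. By \eqref{tail}, \eqref{taylor} and the inequalities of Markov and Rosenthal, the following bounds hold for all $1\le|\alpha|<K$ outside an event of probability $\cO(N^{-m})$:
\begin{gather}
\max_{i\le N}\frac{|\partial^\alpha f(\eps_i)|}{f(\eps_i)}\le b,\qquad
\Big|\sum_{i=1}^N\big(\ell_\alpha(\eps_i)-\E\ell_\alpha(\eps_1)\big)\Big|\le\frac{b\sqrt N}d,\label{good1}\\
\int_{|t|\le2b}|L-\tilde L|\le N^{-m},\qquad\int_{|t|>2b}\bar q\le N^{-m}.\label{good2}
\end{gather}
From now on we assume these bounds.

For complex $u$ with $|u|\le c/b$ we have $|p_{\eps_i}(u)|\le1/2$, so $\log(1+p_{\eps_i}(u))$ is analytic and bounded there. Its Taylor polynomial of degree $K-1$ is $\sum_{1\le|\alpha|<K}\ell_\alpha(\eps_i)u^\alpha/\alpha!$. By Cauchy's estimate, the remainder is $\cO((b|u|)^K)$ for $|u|\le c/(2b)$. Since $\E\nabla\log f(\eps_1)=0$ and $\E\nabla^2\log f(\eps_1)=-E_d$, we obtain for $|t|\le2b$
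\[
\log\tilde L(t)=\langle S,t\rangle-\tfrac12|t|^2+Q(t)+\cO(N^{1-K/4}),\qquad S=N^{-1/2}\sum_i\nabla\log f(\eps_i).
\]
By \eqref{good1}, $|S|\le b$, and $Q$ is a polynomial of degree less than $K$ with coefficients $\cO(b/\sqrt N)$.

We have $b^K/\sqrt N=N^{-2/5}$. Hence the values of $Q$ on $\{|t|\le2b\}$ and the coefficients of $Q(S+\cdot)$ are $\cO(N^{-2/5})$. Replacing $e^Q$ by its Taylor polynomial of degree $K-1$ in $Q$ gives
\[
\tilde L(t)=c_S\,\phi(t-S)\big(1+P(t-S)+\cO(N^{-m})\big),\qquad|t|\le2b .
\]
Here $c_S=(2\pi)^{d/2}e^{|S|^2/2}\ge1$, and $P$ is a polynomial of degree less than $K^2$ with coefficients $\cO(N^{-2/5})$. For $|t|>2b$ we have $|t-S|>b$, so $\phi(t-S)(1+|P(t-S)|)$ has mass $\cO(N^{-m})$ on that set. With \eqref{good2} we conclude that
\[
\big\|c_S^{-1}L\1_{\{|t|\le2b\}}-\phi(\cdot-S)(1+P(\cdot-S))\big\|_1=\cO(N^{-m}).
\]
The second function has integral $1+\cO(N^{-2/5})$. Normalising both functions and using \eqref{good2} again, we find
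\begin{equation}\label{post}
\|\bar q(S+\cdot)-\phi(1+P)\|_1=\cO(N^{-m})
\end{equation}
for a new polynomial $P$ with the same bounds and with $\int\phi P=0$.

\emph{Step 5: deconvolution.} Expanding $P$ in Hermite polynomials gives $\phi P=\mathcal A\phi$. Here $\mathcal A$ is a differential operator of order less than $K^2$, with no term of order zero and with constant coefficients of size $\cO(N^{-2/5})$. Put
\[
g_-=(1+\mathcal A)\phi_\vartheta,\qquad g_+=\sum_{j<3m}(-\mathcal A)^j\phi_\vartheta .
\]
Then
\[
\phi_{1-\vartheta}*g_-=\phi(1+P),\qquad
\big(\phi(1+P)\big)*g_+=\phi_{1+\vartheta}-(-\mathcal A)^{3m}\phi_{1+\vartheta},
\]
and the last term has $L^1$-norm $\cO(N^{-6m/5})$.

Both $g_\pm$ integrate to one. They have the form $\phi_\vartheta(1+P_\pm)$ with polynomials $P_\pm$ of bounded degree and coefficients $\cO(N^{-2/5})$. By \eqref{pos} with exponent $3m$, they are within $\cO(N^{-6m/5})$ of probability densities in $L^1$. Together with \eqref{post}, this gives $e(\bar q)=\cO(N^{-m})$ whenever \eqref{good1} and \eqref{good2} hold. Since $e\le4$, the lemma follows.
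\end{proof}

\subsection*{Proof of Theorem \ref{theo2}}

Choose $\gamma\in(0,1)$ with $5\gamma/2\le(2\beta-1)/4-a$, and an integer $m\ge2/\gamma$. Take $h\asymp n^{\gamma-1}$, $B_j$ and $N_{pj}$ as in Assumption \ref{ass2}. By that assumption and the continuity of $\nu_p$,
\begin{equation}\label{counts}
N_{pj}/h=(1+o(1))\,n\nu_p(t)\qquad\text{uniformly in }p,\ j\text{ and }t\in B_j .
\end{equation}
In particular $N_{pj}\asymp n^\gamma$. Let $X^h$ be the frozen signal, which equals $X_{(j-1)h}$ on $B_j$. It is a resampling of range $h$. We show that $X$ can be replaced by $X^h$ in both experiments, and then compare the frozen experiments.

\emph{Step 1: freezing the discrete data.} For each $p$, divide $B_j$ into $N_{pj}$ intervals of equal length. On the $i$th of these, let $X^{\kappa,p}$ equal $X^p$ at the $i$th sampling time of group $p$ in $B_j$, the times being in increasing order. This is a resampling of range $h$. Put
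\[
\tau=n^{-\gamma},\qquad\lambda=\max_{p,j}N_{pj}/(h\tau^2)\asymp n^{1+2\gamma}.
\]

Consider the following randomisation of a white noise observation with precision $\lambda E_d$. First take the mean of group $p$ over each of its small intervals. The error variance of this mean is $N_{pj}/(\lambda h)\le\tau^2$ in each coordinate. Next add independent Gaussian noise to raise the variance to $\tau^2$. Finally add an independent vector with the density $g_p$ that Lemma \ref{lem2} provides for $f_p$.

For the signal $X^\kappa$, the output is \eqref{E2} with error densities $g_p*\phi_{\tau^2}$. For the signal $X^h$, it is the same model with $X^h$ in place of $X$. There are $\cO(n)$ observations, so replacing $g_p*\phi_{\tau^2}$ by $f_p$ costs $\cO(n\tau^{2m})=\cO(n^{-1})$ in total variation. By Proposition \ref{prop1}, jointly with any mark, the laws of \eqref{E2} for $X$ and for $X^h$ therefore differ by
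\[
\cO\big(n^{-1}+(\lambda^{3/2}h^{1+\beta})^{1/2}\big)=\cO\big(n^{1/4-\beta/2+(4+\beta)\gamma/2}\big)=\cO(n^{-a}).
\]

\emph{Step 2: freezing the white noise model.} Proposition \ref{prop1} and (R1), now with $\lambda\asymp n$, show that replacing $X$ by $X^h$ in $\cE_3((1\pm\vartheta)n)$ also costs $\cO(n^{-a})$, jointly with any mark.

\emph{Step 3: the frozen experiments.} Conditionally on the signal, the frozen discrete data consist of independent samples of sizes $N_{pj}$ from the densities $f_p(\cdot-x_{pj})$, where $x_{pj}=X^p_{(j-1)h}$. Apply Lemma \ref{lem3}, with $\vartheta/3$ in place of $\vartheta$, independently to each pair $(p,j)$. The total error in either direction is $\cO(h^{-1}n^{-\gamma m})=\cO(n^{-1})$. It is uniform in the signal, so it also bounds the error jointly with a mark.

By (R2), a vector with law $\mathbf N(x_{pj},(1\pm\vartheta/3)(N_{pj}I_p)^{-1})$ is exactly equivalent to observing $X^{h,p}$ on $B_j$ in white noise with precision $N_{pj}I_p/((1\pm\vartheta/3)h)$. For large $n$ and all $t\in B_j$, \eqref{counts} gives
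\[
(1-\vartheta)n\nu_p(t)\le\frac{N_{pj}}{(1+\vartheta/3)h}\qquad\text{and}\qquad\frac{N_{pj}}{(1-\vartheta/3)h}\le(1+\vartheta)n\nu_p(t).
\]
Thus the kernels $K_+$, followed by (R2) and (R1), map the frozen discrete data to the frozen version of $\cE_3((1-\vartheta)n)$. Conversely, (R1) and (R2), followed by the kernels $K_-$, map the frozen version of $\cE_3((1+\vartheta)n)$ to the frozen discrete data. None of these kernels depends on the law of $X$. The triangle inequality with Steps 1 and 2 completes the proof.\hfill$\Box$

\subsection*{Proofs of the corollaries}

For Corollary \ref{cor1}, let $V$ be $\Psi$ rounded to a grid of mesh $1/(nv_n)$. It takes polynomially many values, so it is a mark for large $n$. Replacing $\Psi$ by $V$ changes every risk by $\cO(1/n)$. Composing an estimator in $\cE'$ with a kernel from $\cE$ to $\cE'$ therefore gives
\[
\mathcal R_n(\cE)\le\mathcal R_n(\cE')+\delta^*(\cE,\cE')+\cO(1/n).
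\]
Theorems \ref{theo1} and \ref{theo2} now yield the claim.

For Corollary \ref{cor2}, use the clock $\Lambda_t=\int_0^t(|b_s|+\|\Sigma_s\|)\,ds$. Let $q=2$. By the Cauchy--Schwarz inequality and the absolute continuity of the integral,
\[
\sqrt n\sup_{0\le t-s\le1/n}(\Lambda_t-\Lambda_s)\to0\qquad\text{almost surely}.
\]
Fix $R,u>0$. Stop $X$ as soon as $\Lambda_t$ reaches $R$ or $\Lambda_t-\Lambda_{(t-1/n)^+}$ reaches $un^{-1/2}$. This happens with probability at most $\P(\Lambda_1\ge R)+o(1)$. For the stopped process, the proof of the upper bound in Theorem \ref{theo1} applies with $h=1/n$ and $\omega=un^{-1/2}$. It gives an error of at most $C\sqrt u$, where $C$ does not depend on $n$ or $u$. Let $n\to\infty$, then $u\to0$, then $R\to\infty$.

If $q>2$, stop $X$ when $\int_0^t(|b_s|+\|\Sigma_s\|)^q\,ds$ reaches $R^q$. By H\"older's inequality the stopped process belongs to $\cS_d(1-1/q,R)$. Apply Theorem \ref{theo2}, whose kernels do not depend on $R$, and let $R\to\infty$.\hfill$\Box$

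\end{document}
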